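\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\vir}{\mathrm{vir}}
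\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}

\title[Lifting discs and additivity of the Kobayashi pseudodistance]{Lifting holomorphic discs in families of log-varieties and additivity of the Kobayashi pseudodistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the lifting form of S\l odkowski's $\lambda$-lemma to fibers of any dimension. A smooth projective or K\"ahler family over the unit disc has, over every smaller disc, a holomorphic section through any point of the central fiber that lies on no rational curve. We also prove a logarithmic version. It follows that a smooth K\"ahler morphism is a submetry for the Kobayashi pseudodistances.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the theory of families of curves rests on two principles. The first is algebraic: the relative canonical sheaf is positive. The second is analytic: when a smooth curve varies over a disc, its points can be carried along holomorphically.

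The first principle is now understood in all dimensions. Kov\'acs and Patakfalvi \cite{KP17} established it for stable log-varieties. They deduced that the moduli spaces of these are projective, and that log-Kodaira dimension is subadditive when the general fiber is of log general type. See \cite{FX26} for an analytic approach to the latter result and \cite{OAI26} for a recently announced proof of subadditivity in general. For \emph{smooth} morphisms there is also a principle in the opposite direction, according to which the base inherits the positivity of the total space. It is made precise in Popa's conjectures \cite{Pop21} and is closely tied to the hyperbolicity of moduli spaces \cite{VZ03,TY15,CP19}.

The second principle is the $\lambda$-lemma. Its sharp form was asked for by Sullivan and Thurston \cite{ST86} and proved by S\l odkowski \cite{Slo91}: if finitely many points of $\bP^1$ move holomorphically over the unit disc $\bD$ without colliding, then any further point can be moved with them, over all of $\bD$. Earle, Kra and Krushkal' \cite{EKK94} extended this to Riemann surfaces, so that holomorphic discs in Teichm\"uller space lift to the universal curve through any point. These results belong to the theory of quasiconformal maps, which has no comparable counterpart in several variables.

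Our main result is that the lifting statement nevertheless holds in every dimension. We work over $\bC$ and write $\bD_r$ for the open disc of radius $r$.

\begin{theorem}[= Theorem \ref{thm:lifting}]\label{thm:intro_lifting}
Let $f:X\to\bD$ be a smooth projective, or K\"ahler, family, let $x\in X_0$, and let $0<r<1$.
\begin{enumerate}
\item There is a holomorphic section $u:\bD_r\to X$ such that $u(0)$ is joined to $x$ by a possibly empty chain of rational curves in $X_0$. In particular, $u(0)=x$ if $x$ lies on no rational curve of $X_0$.
\item Let $D\subset X$ be a relative normal crossing divisor which is the support of an $f$-nef effective divisor. If $x\notin D$ and $x$ lies on no log rational curve of $(X_0,D_0)$, then there is a holomorphic section $u:\bD_r\to X\setminus D$ with $u(0)=x$.
\end{enumerate}
\end{theorem}

Sections through $x$ obviously exist for small $r$. The content of the theorem is that $r$ is arbitrary, however wildly the fibers vary. When the fibers in (1) are Kobayashi hyperbolic one may take $r=1$ (Corollary \ref{cor:whole_disc}).

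According to conjectures of Kobayashi, Lang and Campana \cite{Kob98,Cam04}, the analytic counterpart of the positivity of the log canonical divisor is the Kobayashi pseudodistance $d$. Theorem \ref{thm:intro_lifting} shows that in a smooth family the pseudodistance of the base can be recovered exactly from that of the total space.

\begin{theorem}[see Theorem \ref{thm:submetry}]\label{thm:intro_submetry}
Let $f:X\to Y$ be a smooth projective, or K\"ahler, family over a connected complex space. Then for all $x\in X$ and $y\in Y$,
\[
 d_Y(f(x),y)=\inf_{x'\in X_y} d_X(x,x').
\]
The same holds for $X\setminus D\to Y$ if $(X,D)\to Y$ is a projective log-smooth family, $D$ is the support of an $f$-nef effective divisor, and the fibers have non-negative log-Kodaira dimension.
\end{theorem}

\begin{corollary}[see Corollary \ref{cor:additivity}]\label{cor:intro}
Let $f:X\to Y$ be a smooth projective, or K\"ahler, family over a connected complex space.
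\begin{enumerate}
\item $X$ is (complete) hyperbolic if and only if $Y$ is (complete) hyperbolic and all fibers are hyperbolic.
\item If the pseudodistance of every fiber vanishes, then $d_X=f^*d_Y$.
\item If the pseudodistances of $Y$ and of one fiber vanish, then $d_X$ vanishes.
\end{enumerate}
\end{corollary}

No assumption is made on the canonical class of the fibers, and the minimal model program is not used. In (1) the ``if'' part is classical. The ``only if'' part was known for fiber bundles \cite{Roy74}, and for projective $Y$ and canonically polarized fibers it can be deduced from \cite{VZ03}. Statements like (2) and (3) are predicted by Campana's conjectures \cite{Cam04}. Earlier results of this kind use special features of the fibers, such as the group law on an elliptic curve \cite{BL00}.

Finally we return to moduli. The following is a short consequence of Theorem \ref{thm:intro_lifting} and the Hamiltonian no-torsion theorems of \cite{AS23,BSWX26}.

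\begin{theorem}[= Theorem \ref{thm:teich}]
Every connected component of the analytic moduli stack of canonically polarized manifolds is the quotient $[\sT/\Gamma]$ of a complex space by a discrete group. The universal family over $\sT$ has the lifting property of Theorem \ref{thm:intro_lifting}(1) along every holomorphic disc.
\end{theorem}

The method comes from symplectic topology. Gromov \cite{Gro85} solved inhomogeneous Cauchy--Riemann equations by viewing their solutions as pseudoholomorphic graphs. Chirka \cite{Chi04}, see also \cite{CR98}, used such an equation on $\bP^1$ to reprove S\l odkowski's theorem, and our construction is a coordinate-free version of his. The work of Seidel and McDuff \cite{Sei97,McD00} shows, by counting sections, that a smooth projective family over $\bP^1$ has a section. Part (1) of Theorem \ref{thm:intro_lifting} is a local relative of that theorem. What we add is the combination of these ideas for arbitrary fibers, the control of the boundary divisor, and the consequences above.

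These results are narrower than those of \cite{KP17}, and they fall short of the problem that motivates them. Campana's conjectural description of the pseudodistance of an arbitrary fiber space requires control at the singular fibers, and we obtain none. We also do not know whether one may always take $r=1$, whether the positivity assumption on $D$ is necessary, or whether $\Gamma$ can be taken finite.

\subsection{Outline of the proof}

Choose a smooth map $\phi:\bP^1\to\bD$ which is the identity on $\bD_r$. The pullback of $X$ by $\phi$ is a compact almost complex manifold fibered over $\bP^1$. Over $\bD_r$ it is the original holomorphic family, so it suffices to find a pseudoholomorphic section over $\bP^1$. Replacing $\phi$ by $s\phi$, for $0\le s\le1$, deforms this manifold to $\bP^1\times X_0$, where exactly one constant section passes through $x$.

\subsubsection*{The case of $D=0$ and no rational curves in the fibers}
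The sections through $x$ in the class of the constant section form a compact space. Their signed count is independent of $s$, so it equals $1$.

\subsubsection*{The case of $D=0$ and arbitrary fibers}
Now sections may sprout rational curves in the fibers, and the count has to be made with the virtual fundamental class. It produces a section with some rational curves attached, and we discard these.

\subsubsection*{The case of $D\ne0$}
We choose the almost complex structures so that $D$ stays pseudoholomorphic. The difficulty is that a limit of sections disjoint from $D$ may meet $D$, or fall into it. An intersection computation on each connected component of the preimage of $D$ shows that this can only happen if $x$ lies on a log rational curve. So the sections avoiding $D$ form an open and closed set, which can be counted separately.

\subsection{An important example}\label{sec:example}

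Smoothness cannot be weakened to stability, even for curves. Let $S$ be the product of two curves of genus at least two, and let $a_0,a_1,a_2$ be general sections of a sufficiently ample line bundle on $S$. Set
\[
 X=\{a_0\lambda^2+a_1\lambda\mu+a_2\mu^2=0\}\subset S\times\bP^1 .
\]
Then $X\to\bP^1$ is a family of stable curves. The $a_i$ have no common zero, so $X\to S$ is finite and $X$ is hyperbolic. Hence distinct fibers are at positive distance, although $d_{\bP^1}=0$. Both Theorem \ref{thm:intro_submetry} and the lifting of discs therefore fail for this family.

Nor can the disc be replaced by an arbitrary contractible Stein manifold: by \cite{Hub76}, the universal curve over Teichm\"uller space has no holomorphic section in genus at least three.

\subsection{Organization}

Section \ref{sec:basic} contains the definitions and the quoted results on stable maps. The almost complex structures are constructed in Section \ref{sec:closing}, and the lifting theorem is proved in Section \ref{sec:lifting}. Section \ref{sec:kobayashi} treats the Kobayashi pseudodistance and Section \ref{sec:moduli} the moduli stack.

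\section{Basic tools and definitions}\label{sec:basic}

Outside Section \ref{sec:moduli}, complex spaces are reduced.

\begin{definition}\label{def:family}
A \emph{log-smooth family} $f:(X,D)\to Y$ is a proper surjective holomorphic map with connected fibers, together with an analytic subset $D\subset X$, which locally on $X$ is isomorphic to the projection
\[
 Y\times\bigl(\bC^n,\{w_1\cdots w_k=0\}\bigr)\to Y
\]
for some $0\le k\le n$. We call $w_1,\dots,w_n$ \emph{adapted coordinates}, and we write $U=X\setminus D$. If $D=0$ we speak of a \emph{smooth family}.

The family is \emph{K\"ahler} if some class in $H^2(X,\bR)$ restricts to a K\"ahler class on every fiber. This holds if $X$ is a K\"ahler manifold or carries an $f$-ample line bundle.
\end{definition}

\begin{definition}\label{def:admissible}
The boundary $D$ is \emph{admissible} if there is a Cartier divisor $E$ on $X$ such that
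\begin{enumerate}
\item in adapted coordinates $E$ has an equation $w_1^{a_1}\cdots w_k^{a_k}$ with all $a_i>0$, and
\item $E\cdot C\ge0$ for every rational curve $C\subset D$ contained in a fiber.
\end{enumerate}
\end{definition}

Thus $D$ is admissible if it is the support of an $f$-nef effective divisor, and also if the $D_y$ contain no rational curves. All the properties defined so far are preserved by base change.

\begin{definition}
Let $Z$ be a compact complex manifold and $\Delta\subset Z$ a normal crossing divisor. A \emph{log rational curve} of $(Z,\Delta)$ is a non-constant holomorphic map $g:\bP^1\to Z$ such that $g^{-1}(\Delta)$ has at most one point.
\end{definition}

\begin{lemma}\label{lem:dense}
If $Z$ is projective and $\kappa(K_Z+\Delta)\ge0$, then the points of $Z\setminus\Delta$ lying on no log rational curve are dense.
\end{lemma}

\begin{proof}
The log rational curves with $g^{-1}(\Delta)\subseteq\{\infty\}$ are parametrized by countably many irreducible varieties $T$, each with an evaluation map $T\times\bA^1\to Z\setminus\Delta$. Suppose one of these is dominant. After replacing $T$ by a general subvariety of dimension $\dim Z-1$, it is also generically finite. Logarithmic pluricanonical forms then pull back injectively \cite[Chapter 11]{Iit82}, whereas $T\times\bA^1$ has none. So no evaluation map is dominant, and Baire's theorem applies.
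\end{proof}

Recall that a real $2$-form $\omega$ \emph{tames} an almost complex structure $J$ if $\omega(\xi,J\xi)>0$ for all $\xi\neq0$. The next lemma is standard; the patching argument is Thurston's.

\begin{lemma}\label{lem:trivialization}
Let $f:X\to\bD$ be a smooth K\"ahler family and $F=X_0$. There are a symplectic form $\omega_F$ on $F$ and a diffeomorphism $\Theta:\bD\times F\to X$ over $\bD$, with $\Theta(0,\cdot)=\id$, such that for every $t$ the form $\omega_F$ tames the pullback under $\Theta(t,\cdot)$ of the complex structure of $X_t$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a class as in Definition \ref{def:family}. For each $t$ choose a K\"ahler form on $X_t$ representing $\alpha$, and pull it back to $X$ using a differentiable trivialization. This gives a closed form $\omega_t$ on $X$ of class $\alpha$, which tames the fibers over a neighborhood of $t$. Write $\omega_t=\omega_0+d\beta_t$. Take a locally finite partition of unity $\{\rho_i\}$ on $\bD$ subordinate to these neighborhoods, with corresponding points $t_i$, and put
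\[
 \omega=\omega_0+d\Bigl(\sum_i(\rho_i\circ f)\,\beta_{t_i}\Bigr).
\]
On each fiber $\omega$ is a convex combination of taming forms, so it is taming, and in particular non-degenerate.

The $\omega$-orthogonal complements of the fibers therefore form a connection. If $W$ is a horizontal lift, then $\iota_W\omega$ vanishes on the fibers, and hence so does $L_W\omega=d\iota_W\omega$. Thus parallel transport preserves the forms $\omega|_{X_t}$. Let $\omega_F=\omega|_F$ and let $\Theta$ be parallel transport along the radii.
\end{proof}

\begin{notation}\label{not:stable}
Let $(P,\Omega)$ be a compact symplectic manifold, $(J_s)_{s\in[0,1]}$ a smooth family of $\Omega$-tame almost complex structures, and $A\in H_2(P,\bZ)$. We denote by $\sS_s$ the space of $J_s$-holomorphic stable maps $v:\Sigma\to P$ of genus zero and class $A$ with one marked point. Here $\Sigma$ is a nodal curve whose components are spheres and whose dual graph is a tree. We give $\sS=\bigsqcup_s\sS_s$ the Gromov topology, and let $\ev:\sS\to P$ be evaluation at the marked point. The expected real dimension of $\sS_s$ is
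\[
 e=\dim_{\bR}P+2c_1(P)\cdot A-4 .
\]
\end{notation}

The proof of the lifting theorem uses the following two results and nothing else from symplectic topology.

\begin{theorem}[Gromov compactness; {\cite{Gro85}, \cite[Chapter 5]{MS12}}]\label{thm:gromov}
The space $\sS$ is compact and metrizable, and $\ev$ and $\sS\to[0,1]$ are continuous. If $v_j:\Sigma_j\to P$ converges to $v:\Sigma\to P$, then for large $j$ there are continuous surjections $c_j:\Sigma_j\to\Sigma$ such that
\begin{enumerate}
\item $c_j$ is an orientation preserving homeomorphism over the smooth locus of $\Sigma$, and the preimage of each node is a node or a circle, and
\item the uniform distance between $v_j$ and $v\circ c_j$ tends to zero.
\end{enumerate}
\end{theorem}

\begin{theorem}[Virtual fundamental class; {\cite{FO99}, \cite[\S\S5 and 9]{Par16}}]\label{thm:vfc}
For $i=0,1$ there is a linear functional $[\sS_i]^{\vir}$ on the \v Cech cohomology group $\check H^e(\sS_i,\bQ)$, with the following properties.
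\begin{enumerate}
\item For every $\eta\in\check H^e(\sS,\bQ)$ we have $[\sS_0]^{\vir}(\eta|_{\sS_0})=[\sS_1]^{\vir}(\eta|_{\sS_1})$.
\item If every point of $\sS_i$ is an embedded sphere with surjective linearized Cauchy--Riemann operator, then $\sS_i$ is an oriented $e$-manifold and $[\sS_i]^{\vir}$ is its fundamental class.
\end{enumerate}
\end{theorem}

Property (1) says that $[\sS_1]^{\vir}-[\sS_0]^{\vir}$ is the boundary of the virtual class of $\sS$. It is the statement from which the independence of Gromov--Witten invariants of $J$ is deduced.

\section{Closing up the disc}\label{sec:closing}

In this section we embed the part of a family lying over $\bD_r$ into a compact almost complex manifold that deforms to a product.

\begin{notation}\label{not:setup}
Let $f:(X,D)\to\bD$ be a K\"ahler log-smooth family of relative dimension $n$, and fix $0<r<1$. Let $t$ be the coordinate on $\bD$, and let $F$, $\omega_F$ and $\Theta$ be as in Lemma \ref{lem:trivialization}. We do not require $\Theta$ to respect $D$. We make the following choices.

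\smallskip
\noindent\textsf{(A)} The map $T_X(-\log D)\to f^*T_{\bD}$ is a surjection of vector bundles. Choose a $C^\infty$ section $V$ of $T_X(-\log D)$ lifting $\partial/\partial t$. In adapted coordinates,
\begin{equation}\label{eq:V}
 V=\frac{\partial}{\partial t}+\sum_{i\le k}b_i\,w_i\frac{\partial}{\partial w_i}+\sum_{i>k}b_i\frac{\partial}{\partial w_i}
\end{equation}
with smooth functions $b_i$. Let $\pi:T_X\to T_{X/\bD}$ be the complex linear projection with kernel $\bC V$. As usual we identify $T_X$ with the real tangent bundle.

\smallskip
\noindent\textsf{(B)} Choose a smooth function $\chi:\bC\to[0,1]$ with compact support in $\bD$ and with $\chi=1$ on $\bD_r$. Define $\phi:\bP^1\to\bD$ by $\phi(z)=\chi(z)z$ and $\phi(\infty)=0$.

\smallskip
\noindent\textsf{(C)} Put $P=\bP^1\times F$ and $A=[\bP^1\times\{\mathrm{pt}\}]$. For $s\in[0,1]$ define
\[
 \Psi_s:P\to X,\qquad \Psi_s(z,q)=\Theta(s\phi(z),q).
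\]
It maps $\{z\}\times F$ diffeomorphically onto $X_{s\phi(z)}$, and $\Psi_s(0,q)=q$ for all $s$.

\smallskip
\noindent\textsf{(D)} The bundle map
\begin{equation}\label{eq:iso}
 TP\longrightarrow \mathrm{pr}_1^*T_{\bP^1}\oplus\Psi_s^*T_{X/\bD},\qquad
 (\zeta,\xi)\longmapsto\bigl(\zeta,\ \pi\,d\Psi_s(\zeta,\xi)\bigr)
\end{equation}
is a real linear isomorphism. Let $J_s$ be the almost complex structure on $P$ for which it is complex linear.
\end{notation}

\begin{lemma}\label{lem:tame}
There is a symplectic form on $P$ taming every $J_s$. Furthermore, $J_0$ is the product complex structure.
\end{lemma}

\begin{proof}
By construction $J_s(\zeta,\xi)=(i\zeta,\ I\xi+\nu\zeta)$, where $I$ is the complex structure of $X_{s\phi(z)}$ transported to $F$, and $\nu$ is a linear map depending smoothly on $(s,z,q)$. Fix a Riemannian metric on $F$, and let $\sigma$ be the Fubini--Study form on $\bP^1$. By compactness and Lemma \ref{lem:trivialization} there are constants $a,b>0$ such that $\Omega=C\sigma+\omega_F$ satisfies
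\[
 \Omega\bigl((\zeta,\xi),J_s(\zeta,\xi)\bigr)\ \ge\ C|\zeta|^2+a|\xi|^2-b|\zeta||\xi| .
\]
This is positive definite for $C>b^2/4a$. The last assertion holds because $\Psi_0(z,q)=q$.
\end{proof}

We may therefore use Notation \ref{not:stable}. Since $c_1(P)\cdot A=2$, the expected dimension is $e=2n+2=\dim_{\bR}P$.

\begin{lemma}\label{lem:zero}
The map $\ev:\sS_0\to P$ is a homeomorphism, and it identifies $[\sS_0]^{\vir}$ with the fundamental class of $P$, up to sign.
\end{lemma}

\begin{proof}
Let $v\in\sS_0$. Its projection to $F$ is holomorphic and has zero $\omega_F$-area, so it is constant. Its projection to $\bP^1$ has degree one. With a single marked point, stability excludes contracted components. So $v$ is one of the spheres $\bP^1\times\{q\}$ with a marked point, and $\ev$ is a continuous bijection of compact spaces. Finally $v^*T_P\simeq\sO(2)\oplus\sO^{\oplus n}$ has no first cohomology, so Theorem \ref{thm:vfc}(2) applies.
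\end{proof}

Let $v:\Sigma\to P$ be a point of $\sS_s$. The projection $P\to\bP^1$ is $J_s$-holomorphic, so $\Sigma\to\bP^1$ is holomorphic of degree one. Exactly one component $\Sigma_0$, the \emph{main component}, maps isomorphically onto $\bP^1$, and we identify it with $\bP^1$. The other components are contracted in $\bP^1$, and we call them \emph{vertical}.

\begin{lemma}\label{lem:holomorphic}
Let $v\in\sS_s$ and put $u=\Psi_s\circ v:\Sigma\to X$.
\begin{enumerate}
\item On each vertical component, $u$ is a holomorphic map into a fiber of $f$.
\item On $\Sigma_0$ we have $f\circ u=s\phi$, and $\pi\circ du$ is complex linear.
\item If $s=1$, then $u$ restricts to a holomorphic section of $f$ on $\bD_r\subset\Sigma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:iso}, $\pi\circ du$ is complex linear on every component. This gives (1) and (2). In (3), $f\circ u$ is the identity of $\bD_r$, so $df\circ du$ is complex linear too. As $(df,\pi)$ is a complex linear isomorphism on $T_X$, it follows that $du$ is complex linear.
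\end{proof}

The reason for choosing $V$ logarithmic is the following positivity of intersections.

\begin{lemma}\label{lem:positive}
Let $u$ be as in Lemma \ref{lem:holomorphic}, let $C$ be a component of $\Sigma$, and let $E$ satisfy Definition \ref{def:admissible}(1). Either $u(C)\subseteq D$, or $C\cap u^{-1}(D)$ is finite and the local intersection number of $u|_C$ with $E$ is positive at each of its points.
\end{lemma}

\begin{proof}
This is clear for vertical components, so let $C=\Sigma_0$. By \eqref{eq:V}, for $i\le k$ we have $dw_i\circ\pi=dw_i-b_iw_i\,dt$. Lemma \ref{lem:holomorphic}(2) therefore gives
\[
 \dbar(w_i\circ u)=(b_i\circ u)\,(w_i\circ u)\,\dbar(s\phi).
\]
For the local equation $\tau=\prod w_i^{a_i}$ of $E$ we obtain $\dbar(\tau\circ u)=(\tau\circ u)\,\gamma$, where $\gamma$ is a smooth $(0,1)$-form. Locally $\gamma=\dbar g$, and then $e^{-g}(\tau\circ u)$ is holomorphic. So near any point $\tau\circ u$ either vanishes identically or has isolated zeros of positive index. The claim follows because $C$ is connected.
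\end{proof}

\section{The lifting theorem}\label{sec:lifting}

\begin{theorem}\label{thm:lifting}
Let $f:(X,D)\to\bD$ be a K\"ahler log-smooth family, let $x\in U_0$, and let $0<r<1$.
\begin{enumerate}
\item If $D=0$, there is a holomorphic section $u:\bD_r\to X$ such that $u(0)$ is joined to $x$ by a possibly empty chain of rational curves in $X_0$.
\item If $D$ is admissible and $x$ lies on no log rational curve of $(X_0,D_0)$, there is a holomorphic section $u:\bD_r\to U$ with $u(0)=x$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $X=\bD\times\bP^1$ and let $D$ consist of finitely many, and at least three, disjoint graphs. By Montel's theorem a subsequence of the sections in (2) converges as $r\to1$. The limit avoids $D$ by Hurwitz's theorem. This recovers the form of S\l odkowski's theorem recalled in the introduction.
\end{remark}

We keep Notation \ref{not:setup}, put $p=(0,x)\in P$, and define
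\[
 \sN=\bigl\{(s,v)\in\ev^{-1}(p)\ :\ \Psi_s(v(\Sigma))\cap D=\emptyset\bigr\}.
\]
The main step of the proof is the following.

\begin{proposition}\label{prop:closed}
In both cases of Theorem \ref{thm:lifting}, $\sN$ is open and closed in $\ev^{-1}(p)$.
\end{proposition}

\begin{proof}
There is nothing to prove if $D=0$, so assume we are in case (2), and let $E$ be as in Definition \ref{def:admissible}. Openness follows from Theorem \ref{thm:gromov}(2), since $D$ is closed.

Let $(s_j,v_j)\in\sN$ converge to $(s,v)$. Put $u_j=\Psi_{s_j}\circ v_j$ and $u=\Psi_s\circ v$, and suppose that $Z=u^{-1}(D)$ is not empty. By Lemma \ref{lem:positive}, $Z$ is a union of components of $\Sigma$ and finitely many points. Moreover $Z\ne\Sigma$, because the marked point maps to $x\notin D$.

\smallskip
\noindent\emph{Step 1: Every connected component $W$ of $Z$ contains $\Sigma_0$.}
Consider the pairs $(C,q)$, where $C$ is a component of $\Sigma$ not contained in $Z$ and $q\in C\cap W$. There is at least one such pair, as $\Sigma$ is connected and $W\ne\Sigma$. Let $m_{C,q}$ be the local intersection number of $u|_C$ with $E$ at $q$. It is positive by Lemma \ref{lem:positive}.

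Let $N$ be the union of $W$ and of a small closed disc in $C$ around $q$, for each pair $(C,q)$. The union $\partial N$ of the boundary circles avoids $Z$ and the nodes. So $u$ maps $(N,\partial N)$ to $(X,U)$, and we may pair it with the class $[E]\in H^2(X,U;\bZ)$ of $E$. Computing component by component,
\begin{equation}\label{eq:intersection}
 \bigl\langle[E],u_*[N]\bigr\rangle=\sum_{C\subseteq W}\deg\,(u|_C)^*\sO_X(E)+\sum_{(C,q)}m_{C,q}.
\end{equation}

On the other hand, let $c_j$ be as in Theorem \ref{thm:gromov} and $N_j=c_j^{-1}(N)$. Then $c_j$ maps the relative fundamental class $[N_j]$ to $[N]$. For large $j$ the maps $u\circ c_j$ and $u_j$ are uniformly close, so they are homotopic as maps $(N_j,\partial N_j)\to(X,U)$. But $u_j$ takes values in $U$. Hence the left side of \eqref{eq:intersection} is zero.

It follows that some component $C\subseteq W$ has negative degree. A vertical component in $W$ is either contracted or maps onto a rational curve in a fiber of $D$, so by admissibility its degree is non-negative. Therefore $\Sigma_0\subseteq W$.

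\smallskip
\noindent\emph{Step 2: Conclusion.}
By Step 1, $Z$ is a connected union of components containing $\Sigma_0$. Follow the path in the dual tree from the component carrying the marked point to $\Sigma_0$. The map $u$ takes the value $x\notin D$ at the beginning of this path and has values in $D$ at its end. Let $C$ be the first component of the path on which $u$ is not constant. Then $x\in u(C)$, so $C\not\subseteq Z$. In particular $C$ is vertical, and $u|_C$ is a holomorphic map into $X_0$.

Since $Z$ is connected and the dual graph is a tree, $C$ meets $Z$ in at most one point. Thus $u|_C$ is a log rational curve through $x$, contrary to the assumption. Hence $Z=\emptyset$ and $(s,v)\in\sN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
We first show that $\sN\cap\sS_1\ne\emptyset$. Suppose otherwise. By Proposition \ref{prop:closed}, $\sN$ and $\sN'=\ev^{-1}(p)\setminus\sN$ are disjoint compact sets. Choose disjoint open neighborhoods $O\supseteq\sN$ and $O'\supseteq\sN'$ in $\sS$ with $O\cap\sS_1=\emptyset$. Since $\sS$ is compact, there is an open ball $B\subset P$ around $p$ with $\ev^{-1}(B)\subseteq O\cup O'$.

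The set $Q=O\cap\ev^{-1}(B)$ is open in $\sS$ and closed in $\ev^{-1}(B)$. In particular $\ev:Q\to B$ is proper. Let $\theta\in H^e_c(B,\bQ)$ be the class of integral one, and let $\eta$ be its image under
\[
 H^e_c(B,\bQ)\xrightarrow{\ \ev^*\ }\check H^e_c(Q,\bQ)\longrightarrow\check H^e(\sS,\bQ),
\]
where the second map is extension by zero. Then $\eta|_{\sS_1}=0$.

Identify $\sS_0$ with $P$ by Lemma \ref{lem:zero}. The set $Q\cap\sS_0$ becomes an open and closed subset of $B$. It contains $p$, because $\Psi_0$ maps $\bP^1\times\{x\}$ to the point $x\notin D$. So it is all of $B$, and $[\sS_0]^{\vir}(\eta|_{\sS_0})=\pm1$. This contradicts Theorem \ref{thm:vfc}(1).

Now take $v\in\sN\cap\sS_1$ and put $u=\Psi_1\circ v$. By Lemma \ref{lem:holomorphic}, $u$ restricts to a holomorphic section $\bD_r\to U$ on the main component. The marked point lies over $0\in\bP^1$. So it is either the point $0\in\Sigma_0$, or it is joined to that point by a chain of vertical components. The non-constant ones among these give a chain of rational curves in $U_0$ from $x$ to $u(0)$. This proves (1). In case (2), a rational curve in $U_0$ is a log rational curve, so the chain is empty and $u(0)=x$.
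\end{proof}

For hyperbolic fibers, the lifting property holds over the whole disc and characterizes smoothness. We use the following classical fact \cite[\S3.11]{Kob98}.

\begin{theorem}\label{thm:classical}
Let $X\to Y$ be a proper holomorphic map all of whose fibers are hyperbolic. If $Y$ is (complete) hyperbolic, then so is $X$.
\end{theorem}

\begin{corollary}\label{cor:whole_disc}
Let $f:X\to\bD$ be a surjective projective morphism from a connected complex manifold, with connected hyperbolic fibers. Then $f$ is smooth if and only if every point of $X$ lies on a holomorphic section $\bD\to X$.
\end{corollary}

\begin{proof}
A map is a submersion at every point of a section, which gives one implication. Conversely, let $f$ be smooth and $x\in X$. After an automorphism of $\bD$ we may assume $f(x)=0$. The fibers contain no rational curves, so for each $r<1$ there is a section $u_r$ over $\bD_r$ with $u_r(0)=x$. These maps decrease Kobayashi distances, and closed balls in $X$ are compact by Theorem \ref{thm:classical}. By the Arzel\`a--Ascoli theorem a subsequence converges, as $r\to1$, to a section over $\bD$.
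\end{proof}

Here is a concrete instance of the logarithmic case.

\begin{corollary}
Let $G_t(z_0,\dots,z_n)$ be a form of degree at least $n+1$ whose coefficients are holomorphic in $t\in\bD$ and whose discriminant vanishes nowhere. For every $a$ in a dense subset of $\{G_0=1\}$ and every $r<1$, the equation $G_t(z(t))=1$ has a holomorphic solution on $\bD_r$ with $z(0)=a$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:lifting}(2) and Lemma \ref{lem:dense} to $D=\{G=0\}\subset\bD\times\bP^n$. Lift the resulting section to $\bC^{n+1}$, and divide by a suitable root of the nowhere vanishing function $G_t(z(t))$.
\end{proof}

\section{Additivity of the Kobayashi pseudodistance}\label{sec:kobayashi}

Let $\rho$ be the Poincar\'e distance on $\bD$. For a connected complex space $Y$, the pseudodistance $d_Y(y,y')$ is the infimum of $\sum_{i=1}^m\rho(0,a_i)$ over all holomorphic maps $h_1,\dots,h_m:\bD\to Y$ and points $a_i\in\bD$ with
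\[
 h_1(0)=y,\qquad h_i(a_i)=h_{i+1}(0),\qquad h_m(a_m)=y'.
\]
It is continuous, it is not increased by holomorphic maps, and it vanishes along rational curves. If $Y$ is hyperbolic it induces the topology of $Y$ \cite[\S\S3.1--3.2]{Kob98}. For a manifold we write $k_Y$ for the infinitesimal Kobayashi--Royden pseudometric.

\begin{theorem}\label{thm:submetry}
Let $f:(X,D)\to Y$ be a K\"ahler log-smooth family over a connected complex space. Assume that either
\begin{enumerate}
\item[(a)] $D=0$, or
\item[(b)] $D$ is admissible, and in every $U_y$ the points lying on no log rational curve of $(X_y,D_y)$ are dense.
\end{enumerate}
Then for all $x\in U$ and $y\in Y$,
\begin{equation}\label{eq:submetry}
 d_Y(f(x),y)=\inf_{x'\in U_y}d_U(x,x').
\end{equation}
Furthermore, if $Y$ is a manifold and $x$ lies on no log rational curve of its fiber, then for every $\xi\in T_{f(x)}Y$,
\begin{equation}\label{eq:infinitesimal}
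 k_Y(\xi)=\inf\bigl\{k_U(\widetilde\xi)\ :\ \widetilde\xi\in T_xU,\ df(\widetilde\xi)=\xi\bigr\}.
\end{equation}
\end{theorem}

\begin{remark}
Equation \eqref{eq:submetry} says that $f$ maps each open ball of $U$ onto the open ball of the same radius in $Y$; this is the meaning of \emph{submetry}. By Lemma \ref{lem:dense}, the density in (b) holds for projective fibers with $\kappa(K_{X_y}+D_y)\ge0$. In particular it holds when $D$ is the support of the boundary of a log-smooth family of stable log-varieties.
\end{remark}

\begin{proof}
In both formulas the inequality $\le$ holds because $f$ is holomorphic.

Fix $\varepsilon>0$. Choose a chain $(h_i,a_i)_{i=1}^m$ from $f(x)$ to $y$, and then $r$ with $\max|a_i|<r<1$, such that
\[
 \sum_i\rho(0,a_i/r)<d_Y(f(x),y)+\varepsilon .
\]
Put $x_0=x$, and suppose that $x_{i-1}\in U_{h_i(0)}$ has been constructed. We claim that there is a holomorphic map $u_i:\bD_r\to U$ with
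\[
 f\circ u_i=h_i|_{\bD_r}\qquad\text{and}\qquad d_U(x_{i-1},u_i(0))<\varepsilon/m .
\]
In case (a), apply Theorem \ref{thm:lifting}(1) to the pullback of the family by $h_i$. The distance is then zero, since the two points are joined by rational curves. In case (b), use the continuity of $d_U$ to find a point of $U_{h_i(0)}$ within distance $\varepsilon/m$ of $x_{i-1}$ that lies on no log rational curve, and apply Theorem \ref{thm:lifting}(2) at that point.

Set $x_i=u_i(a_i)$. Then $d_U(u_i(0),x_i)\le\rho(0,a_i/r)$. So $x_m\in U_y$ satisfies $d_U(x,x_m)<d_Y(f(x),y)+2\varepsilon$, which proves \eqref{eq:submetry}.

For \eqref{eq:infinitesimal}, let $h:\bD\to Y$ satisfy $h(0)=f(x)$ and $\lambda h'(0)=\xi$, with $\lambda>0$. For $r<1$, Theorem \ref{thm:lifting} gives a lift $u:\bD_r\to U$ with $u(0)=x$. The vector $\widetilde\xi=\lambda u'(0)$ lifts $\xi$, and $k_U(\widetilde\xi)\le\lambda/r$. Let $r\to1$ and take the infimum over $\lambda$.
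\end{proof}

\begin{corollary}\label{cor:additivity}
In the situation of Theorem \ref{thm:submetry} the following hold.
\begin{enumerate}
\item If $U$ is (complete) hyperbolic, then $Y$ is (complete) hyperbolic and the $U_y$ are hyperbolic. For $D=0$ the converse holds as well.
\item If $d_{U_y}=0$ for every $y$, then $d_U(x,x')=d_Y(f(x),f(x'))$ for all $x,x'\in U$.
\item If $d_Y=0$ and $d_{U_y}=0$ for one $y$, then $d_U=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Subspaces of a hyperbolic space are hyperbolic. If $y\ne f(x)$, then $U_y$ is a closed set not containing $x$, so the right side of \eqref{eq:submetry} is positive. Hence $Y$ is hyperbolic. If $U$ is complete, its closed balls are compact. By \eqref{eq:submetry}, each closed ball of $Y$ lies in the image of one of them, so it is compact too. The converse is Theorem \ref{thm:classical}.

(2) The function $d_U(x,\cdot)$ is constant on every fiber, so this is \eqref{eq:submetry}.

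(3) By \eqref{eq:submetry} every point of $U$ is at distance zero from $U_y$, which has diameter zero.
\end{proof}

\section{Moduli of canonically polarized manifolds}\label{sec:moduli}

The moduli stack of smooth projective varieties with ample canonical bundle is a separated Deligne--Mumford stack. Let $\sM$ be the analytification of one of its connected components.

\begin{theorem}\label{thm:teich}
There are a complex space $\sT$ and a discrete group $\Gamma$ acting on it such that $\sM\simeq[\sT/\Gamma]$. If $\sX\to\sT$ is the universal family, $h:\bD\to\sT$ is holomorphic and $r<1$, then $h|_{\bD_r}$ lifts to $\sX$ through every point of $\sX_{h(0)}$ that lies on no rational curve. Over each connected component of $\sT_{\mathrm{red}}$, the universal family satisfies \eqref{eq:submetry}.
\end{theorem}

For curves one removes automorphisms by marking the homology. In higher dimension automorphisms may act trivially on homology, so we use a finer marking. That it suffices is a consequence of the following theorem, proved in \cite{AS23} for monotone and negative monotone manifolds and in \cite{BSWX26} in general.

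\begin{theorem}[\cite{AS23,BSWX26}]\label{thm:notorsion}
Let $(M,\omega)$ be a compact connected symplectic manifold with a non-trivial Hamiltonian diffeomorphism of finite order. Then for every compatible almost complex structure $J$, each point of $M$ lies on a non-constant $J$-holomorphic sphere.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:teich}]
Let $Z$ be a canonically polarized manifold with its K\"ahler--Einstein metric. Let $S_Z$ be the unit circle bundle of $K_Z$ and $\alpha_Z$ the real connection form of the Chern connection. Then $d\alpha_Z$ is a non-zero multiple of the pullback of the K\"ahler form. By the uniqueness of the metric, $(S_Z,\alpha_Z)$ is functorial for isomorphisms of $Z$. Call a diffeomorphism between two such bundles \emph{strict} if it preserves the connection forms. A strict diffeomorphism commutes with the circle actions, since these are the Reeb flows.

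\smallskip
\noindent\emph{Step 1: Moser's argument.}
Let $\alpha'$ be a connection form on $S_Z$ that is $C^1$-close to $\alpha=\alpha_Z$, and put $\alpha_\lambda=(1-\lambda)\alpha+\lambda\alpha'$. There is a unique vector field $W_\lambda$ with $\alpha_\lambda(W_\lambda)=0$ and $\iota_{W_\lambda}d\alpha_\lambda=\alpha-\alpha'$. Its time-one map $m(\alpha')$ satisfies $m(\alpha')^*\alpha'=\alpha$. It depends smoothly on $\alpha'$, and $m(\alpha)=\id$.

\smallskip
\noindent\emph{Step 2: Markings.}
Fix $Z_0$ in $\sM$. A \emph{marking} of $Z$ is a path component, in the $C^\infty$ topology, of the space of strict diffeomorphisms $S_{Z_0}\to S_Z$. Let $\Gamma$ be the group of markings of $Z_0$.

In a family over a complex space the K\"ahler--Einstein metrics vary continuously in the $C^\infty$ topology, by the implicit function theorem; see \cite{Sch12}. By Step 1, the pairs $(S_Z,\alpha_Z)$ are then locally trivialized by a continuous family of strict diffeomorphisms. Two such trivializations differ by a locally constant element of $\Gamma$. So the markings form a $\Gamma$-covering of the base, compatibly with base change. This defines a $\Gamma$-covering of separated analytic stacks $\sT\to\sM$.

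\smallskip
\noindent\emph{Step 3: Marked manifolds have no automorphisms.}
Suppose that $g\in\operatorname{Aut}(Z)$ preserves a marking. Then its lift to $S_Z$ is joined to the identity by a continuous path of strict diffeomorphisms. We may approximate this path by a smooth path $\psi_\lambda$ of equivariant diffeomorphisms with the same ends. Composing with $m(\psi_\lambda^*\alpha)$ gives a smooth path of strict diffeomorphisms with the same ends.

Its generating vector field $W$ satisfies $\iota_Wd\alpha=-d(\alpha(W))$, and the function $\alpha(W)$ is invariant under the circle. So the path covers a Hamiltonian isotopy of $Z$ from the identity to $g$. Now $g$ has finite order and $Z$ is not uniruled, so $g=\id$ by Theorem \ref{thm:notorsion}.

\smallskip
Thus $\sT$ has trivial stabilizers. It is therefore a complex space, and $\sM\simeq[\sT/\Gamma]$. The relative canonical bundle of the universal family is relatively ample, so the remaining assertions follow from Theorems \ref{thm:lifting} and \ref{thm:submetry}.
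\end{proof}

\end{document}
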